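\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}\nc{\Pic}{\on{Pic}}\nc{\Hom}{\on{Hom}}\nc{\RHom}{\on{RHom}}
\nc{\End}{\mathcal{E}nd}\nc{\Lie}{\on{Lie}}\nc{\wt}{\on{wt}}\nc{\res}{\on{res}}
\nc{\slp}{\on{sl}}\nc{\HH}{\on{HH}}\nc{\pr}{\on{pr}}\nc{\Fr}{\on{Fr}}\nc{\Sing}{\on{SS}}
\nc{\CC}{\mathbb C}\nc{\QQ}{\mathbb Q}\nc{\ZZ}{\mathbb Z}\nc{\Gm}{\mathbb G_m}
\nc{\cA}{\mathcal A}\nc{\cB}{\mathcal B}\nc{\cC}{\mathcal C}\nc{\cD}{\mathcal D}
\nc{\cG}{\mathcal G}\nc{\cK}{\mathcal K}\nc{\cO}{\mathcal O}\nc{\cP}{\mathcal P}
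\nc{\cQ}{\mathcal Q}\nc{\cW}{\mathcal W}\nc{\cZ}{\mathcal Z}
\nc{\fm}{\mathfrak m}\nc{\ft}{\mathfrak t}\nc{\fg}{\mathfrak g}
\nc{\vk}{\varkappa}\nc{\ck}{\check}\nc{\tT}{\widetilde T^*}

\title[Iwahori quantum Langlands equivalence]{The quantum geometric Langlands equivalence with an Iwahori structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Bun_G'$ be the stack of $G$-bundles on a curve of genus at least two, with an Iwahori structure at one or several points. For every simple group $G$ and every irrational level $c$, we prove that the whole category of twisted D-modules on $\Bun_G'$ is equivalent to the corresponding category for the Langlands dual group at level $-1/rc$. We first quantize a Fourier--Mukai transform between the parabolic Hitchin systems. This identifies certain quotients of the two categories. We then glue the quotients by means of intertwining functors.
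\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notations}
Let $X$ be a smooth connected projective curve over $\CC$ of genus $g\ge2$, and let $S\subset X$ be finite and nonempty. Let $G$ be a connected almost simple group of any isogeny type. It has Cartan group $T$, Weyl group $W$, dual Coxeter number $h^\vee$ and lacing number $r\in\{1,2,3\}$. Objects attached to the dual group $\ck G$ carry a check. Let $\vk\colon\ft\to\ft^*$ be the invariant form for which short coroots have square length $2$. Then $\ck\vk\vk=r$.

The stack $\Bun_G'$ classifies $G$-bundles with a Borel reduction at each point of $S$. We write Picard groups additively. On each connected component,
\[\Pic\otimes\CC=\CC L\oplus\fm,\qquad \fm=(\ft^*)^S.\]
Here $-2h^\vee L$ is the canonical class of $\Bun_G$, and dominant weights are positive on the flag varieties. The coefficient of $L$ is the \emph{level}. Let $D_{c,\lambda}(\Bun_G')$ be the cocomplete DG category of all D-modules twisted by $(c-h^\vee)L+\lambda$. We omit $\lambda$ when it is zero.

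The \emph{walls} in $\fm$ are the root hyperplanes of its factors and the kernels of the forms
\begin{equation}\label{forms}
\lambda\longmapsto\sum_{x\in S}\langle w_x\lambda_x,\varpi\rangle,\qquad w_x\in W,\quad \varpi\text{ a fundamental coweight}.
\end{equation}

\subsection{Work of \cite{Y1} and \cite{OAI}}
The quantum geometric Langlands conjecture predicts that twisted D-modules for $G$ at level $c$ and for $\ck G$ at level $\ck c=-1/rc$ form equivalent categories \cite{St,Ga}. Its version with an Iwahori structure also appears in gauge theory \cite{GW}.

Yang \cite{Y1} resolved the singularities of the Iwahori Drinfeld compactification and deduced a local acyclicity theorem. Its purpose is the local equivalence of \cite{Y2} for twisted Whittaker sheaves on affine flags. The global counterpart of that equivalence is the conjecture for $\Bun'_G$.

The unramified global conjecture was recently proved at irrational level in \cite{OAI}. That theorem does not give the Iwahori case, because sheaves pulled back from $\Bun_G$ generate only a proper subcategory of $D_c(\Bun_G')$.

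\subsection{Content of this paper}
Our main result is the Iwahori conjecture at irrational level.

\begin{thm}\label{main}
For every $c\in\CC\smallsetminus\QQ$ there is an equivalence of DG categories
\[D_c(\Bun_G')\simeq D_{-1/rc}(\Bun'_{\ck G}).\]
\end{thm}

On the way we obtain a statement at all nonzero levels, rational ones included.

\begin{thm}\label{generic}
Let $c\ne0$. If no form \eqref{forms} takes a value in $\QQ+\QQ c$ at $\lambda$, then
$D_{c,\lambda}(\Bun_G')\simeq D_{-1/rc,\,\vk^{-1}\lambda/c}(\Bun'_{\ck G})$.
\end{thm}

In Sections \ref{s2} and \ref{s3} we extend the Fourier--Mukai transform to all fibres of the parabolic Hitchin systems. In Section \ref{s4} we quantize it. The result only sees D-modules through the stable part of their singular support, which is enough for Theorem \ref{generic}.

The exponent $\lambda=0$ lies on every wall, and there are then nonzero D-modules with unstable singular support. In Section \ref{s5} we construct finitely many quotients of $D_c(\Bun'_G)$ to which the quantized transform applies. Together with wall-crossing functors, they detect every object. In Section \ref{s6} we show that they are glued in the same way for $G$ and $\ck G$.

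\subsection{Relation with earlier work}
The proof uses neither \cite{OAI} nor the ordinary geometric Langlands equivalence. Its only input about $\ck G$ is the duality of generic Hitchin fibres \cite{DP,CZ}.

The idea of quantizing the Fourier--Mukai transform is due to Polishchuk--Rothstein \cite{PR} for abelian varieties and to Arinkin \cite{Ar1} for smooth integrable systems. Travkin \cite{Tr} proved a generic quantum equivalence for $GL_N$ in characteristic $p$. Our support estimate follows \cite{Ar2,AF,BM}. The use of split Azumaya quantizations as a source of vector bundles comes from \cite{BK}, and our splitting argument follows \cite{BeB,CZ}. Section \ref{comparison} is close to \cite{MN}. The weight arguments of Section \ref{s5} are modelled on \cite{DG,HL}, and the cutoff at irrational level is the one used in \cite[\S2]{OAI}.

\subsection{Scope}
After microlocalization, the equivalence of Theorem \ref{main} is the quantized Fourier--Mukai transform outside codimension two in the Hitchin base. We do not compare it with the functor predicted by localization and Whittaker coefficients. We also do not treat $g\le1$, or rational $c$ with $\lambda=0$.

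\section{The parabolic Hitchin system}\label{s2}

\subsection{Moduli stacks}
A connected component of $\Bun'_{G_{\rm ad}}$ has fundamental group $H^1(X,\pi_1G_{\rm ad})$. By a \emph{component} we will mean its \'etale cover with fundamental group $H^1(X,\pi_1G)$. Every connected component of $\Bun_G'$ is a $Z(G)$-gerbe over one of these. Let $Y$ be the component lying over the bundle $K_X(S)^{\ck\rho}$, and let $n=\dim Y$.

Let $\tT Y$ classify a point $\mathcal E$ of $Y$ together with a section of $\fg^*_{\mathcal E}\otimes K_X(S)$ whose residues annihilate the nilradicals of the given Borel subalgebras. The residues define a map to $\fm$, with zero fibre $T^*Y$. Let $\mathbb A$ be the Hitchin base for $K_X(S)$, and put
\[\cB=\mathbb A\times_{(\ft^*/W)^S}\fm.\]
This is an affine space, contracted by the scaling action of $\Gm$.

Fix a small dominant $\theta\in\fm_\QQ$ lying on no wall. Stability refers to $L+\theta$ and agrees with semistability. Let $M\subset\tT Y$ be the stable locus, and let $\pi\colon M\to\cB$ be the Hitchin map. We use the following standard facts \cite{Fa,BKV,KSZ,HL}.
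\begin{itemize}
\item $M$ is a separated Deligne--Mumford stack, smooth over $\fm$. It has a relative symplectic form $\omega$ of weight one.
\item $\pi$ is flat with Lagrangian fibres, and the coarse space of $M$ is projective over $\cB$.
\item The coarse space of $Y^{st}$ is projective, and $L+\theta$ is ample on it.
\item The Harder--Narasimhan (HN) stratification of $T^*Y$ is a $\Theta$-stratification.
\end{itemize}

\begin{lem}\label{codim}\
\begin{enumerate}
\item $\tT Y$ is a local complete intersection of the expected dimension. The complements of $Y^{st}$ in $Y$ and of $\tT Y^{st}$ in $\tT Y$ have codimension at least $2$. In particular $\Pic M=\Pic Y$.
\item The points of $M$ with nontrivial automorphisms have codimension at least $6$, and $d\pi$ has corank at least $3$ at them. Every character of an automorphism group comes from a line bundle.
\end{enumerate}
\end{lem}

\begin{proof}
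(1) Consider $G$-bundles with an infinitesimal automorphism $u$ whose generic value lies in an adjoint orbit $O\neq0$. They form a stack of dimension at most $(g-1)(\dim G-\dim O)$ \cite[\S2.10]{BD}. To see this, reduce to the centralizer of the semisimple part, then to the Jacobson--Morozov parabolic, and apply Riemann--Roch.

The orbits of a given dimension depend on at most $\frac12\dim O$ parameters. If $O$ is not nilpotent, then $u(x)\ne0$ imposes a condition on the flag at $x$. So the analogous pairs on $Y$ have dimension at most $n-2$. Hence the points of $Y$ with $i>0$ independent infinitesimal automorphisms have codimension at least $i+2$. By Riemann--Roch, the unstable points of $Y$ have codimension at least $g$. These two estimates give (1).

(2) Let $\mathfrak q\subset\fg_{\mathcal E}$ be the non-invariant part for an automorphism. By Riemann--Roch, the invariant tangent space has codimension $(2g-2+|S|)\on{rk}\mathfrak q\ge6$. It is symplectic, and the Hamiltonian fields of $\pi$ span an isotropic subspace of it. Finally, a finite automorphism group embeds in $T/Z(G)$ through the flag at any $x\in S$.
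\end{proof}

\subsection{Symmetries}
Torsors under the regular centralizer, rigidified by $Z(G)$, act on Higgs bundles \cite{Ng,Yun}. We keep those which preserve $Y$. Call a Higgs bundle \emph{regular} if its Higgs field is everywhere regular. The regular ones form a torsor, trivialized by the Kostant section $0\colon\cB\to M$. This section is stable at the origin, hence everywhere.

The fibrewise identity component $\cG^0$ of this group preserves stability. Its Lie algebra is $\Omega_{\cB/\fm}$, and $df$ acts by the Hamiltonian field $X_f$.

Suppose that $b\in\cB$ lies over no wall. By the residue theorem there are no invariant parabolic reductions, so the whole group acts on $M_b$. Moreover, the regular locus is dense in $M_b$ \cite[\S4.16]{Ng}, so $M_b$ is reduced. Let $\cG$ be the union of $\cG^0$ and of these full fibres.

Let $\delta(b)$ be the largest corank of $d\pi$ on $M_b$ or of $d\ck\pi$ on $\ck M_b$. By generic smoothness,
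\begin{equation}\label{sard}
\{\delta\ge k\}\text{ has codimension at least $k$ in every fibre of }\cB\to\fm.
\end{equation}
Here we identify $\ck\cB$ with $\cB$ by $v\vk$, for a fixed $v\in W^S$ acting on $\fm$. The element $v$ plays no role before Section \ref{s6}.

The generic fibres $A$ and $\ck A$ of $\pi$ and $\ck\pi$ are dual abelian varieties \cite{DP}, \cite[\S3]{CZ}. Their rational first homology groups are the first cohomology groups of $X$ with coefficients in the cameral local systems with fibres $\ft$ and $\ft^*$, and the pairing is Poincar\'e duality.

Write $\phi_N\colon A\to\ck A$ for the map defined by a class $N$. By Grothendieck--Riemann--Roch on the cameral curve, $\phi_L$ is induced by $\vk$, and classes of level zero lie in $\Pic^0A$. The field $X_f$ is built from the differential of an invariant polynomial, and $d(f\circ\vk)=\vk\,df$. Therefore
\begin{equation}\label{pol}
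\phi_{\ck L}\phi_L=r,\qquad \ck X_f=\phi_L(X_f).
\end{equation}
A multiple of $\ck\vk$ defines a map of regular centralizers \cite[\S2.4]{Ng}. Hence a multiple of $\phi_{\ck L}$ extends to a fibrewise isogeny $\psi\colon\ck\cG^0\to\cG^0$ over all of $\cB$.

The inversion $\iota$ of $A$ is induced by a Chevalley involution followed by a change of sign of the Higgs field. So $\iota^*L=L$ and $\iota^*\omega=-\omega$.

\subsection{Fibres in codimension one}

\begin{lem}\label{nodal}
There are conic open sets $\cB^0\subset\cB^1\subset\cB$, pulled back from $\mathbb A$, with the following properties.
\begin{enumerate}
\item $\cB\smallsetminus\cB^1$ has codimension at least $2$, and $\cB^0$ meets every fibre of $\cB\to\fm$.
\item All Higgs bundles over $\cB^1$ are stable, have no automorphisms, and are regular at $S$. Over $\cB^0$, $M$ is an abelian scheme.
\item $\cB^1\smallsetminus\cB^0$ is a smooth divisor $t=0$. Near it $M$ is Mumford's model $(\mathbb T\times(\CC^*)^{n-1})/\ZZ^n$, where $\mathbb T$ is the infinite chain of charts $xy=t$. Its fibres are integral.
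\end{enumerate}
\end{lem}

\begin{proof}
Say that $b\in\mathbb A$ has a \emph{tangency} at a point of $X$ if its $1$-jet there is the image of a $1$-jet of $\fg^*$ based at a non-regular element. The adjoint quotient is not submersive at such elements, and its fibres have finitely many orbits. So these jets have codimension $2$, and they are not dense over any point of $\ft^*/W$.

Let $\cB^0$ be the locus without tangency. It is the open set over which all Higgs bundles are regular. It meets every fibre, because $K_X^d((d-1)S)$ is very ample for $d\ge2$.

The bundles $K_X(S)^d$ separate $2$-jets. So outside codimension $2$, each tangency is a simple tangency with the smooth part of the discriminant, at a point not in $S$. If an invariant parabolic reduction exists, or if the symmetry group is disconnected, then $b$ comes from a proper Levi or endoscopic group \cite[\S\S4.10, 6.3]{Ng}. This locus has codimension at least $\deg K_X(S)\ge3$. Each tangency contributes a copy of $\Gm$ to $\cG^0_b$, and the resulting torus has a fixed point. By \eqref{sard}, only one tangency occurs in codimension one. Automorphisms are excluded by \eqref{sard} and Lemma \ref{codim}.

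Thus at a general point of the tangency divisor the fibre is integral, and $A$ has a connected semi-abelian N\'eron model of toric rank one. Locally $A=(\CC^*)^n/\ZZ^n$, where the period $q_{11}$ is $t$ times a unit and the other $q_{ij}$ are units. The model of \cite{Mum} agrees with $M$ outside codimension $2$. A polarization is relatively ample on both, so they are isomorphic.
\end{proof}

We write $M^1$ for the preimage of $\cB^1$. A singular fibre $M_b$ of $M^1$ has trivial dualizing sheaf. Its normalization $\mathsf n\colon\widetilde M_b\to M_b$ is a $\mathbb P^1$-bundle $\tau\colon\widetilde M_b\to A_b$ over an abelian variety of dimension $n-1$.

\subsection{The Poincar\'e sheaf}
The stack $M\times_\cB\ck M$ is a normal local complete intersection, and its vertical divisors are principal by Lemma \ref{nodal}. So the Poincar\'e bundle of $A\times\ck A$ has a unique reflexive extension $P$. It is $\Gm$-equivariant, and it is invertible wherever one of the two points is regular. Everything we prove about $P$ also holds for its dual $P^\vee$.

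Let $\cP$ be the restriction of $P$ to $\cG\times_\cB\ck M$, and similarly for $\ck\cG$. For sections $a$ of $\cG$ or $\ck\cG$, and for $N\in\Pic\ck M$ of nonzero level, we have
\begin{equation}\label{equiv}
a^*P\simeq P\otimes\cP_a,\qquad \cP_{a+a'}\simeq\cP_a\otimes\cP_{a'},\qquad (ka)^*N\simeq N\otimes\cP_{k'\psi(a)}.
\end{equation}
In the last formula $a\in\ck\cG^0$, the integers $k,k'\neq0$ depend on $N$, and the isomorphism is local in $a$. It suffices to check these formulas on the generic fibre, again by Lemma \ref{nodal}.

\begin{lem}\label{Pnodal}
Over $\cB^1$, the sheaf $P$ is Cohen--Macaulay and flat over both factors. It identifies $\ck\cG_b$ with $\Pic^0M_b$. If $y\in\ck M_b$ is singular, then $P_y$ is the direct image under $\mathsf n$ of a line bundle.
\end{lem}

\begin{proof}
The periods of $\ck A$ are the transposed periods of $A$. The automorphy factors of $P$ are the coordinates on the two tori, which gives the statement about $\Pic^0$. They also show that on $\mathbb T\times_t\mathbb T$, the divisor of $P$ has multiplicity $\pm ij$ along the component indexed by $(i,j)\in\ZZ^2$. So in a chart $xy=x'y'$, the sheaf $P$ is the ideal $(x,x')$ or $(x,y')$. These ideals are Cohen--Macaulay. Their restriction to $x'=y'=0$ is $\cO/(x)\oplus\cO/(y)$.
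\end{proof}

\subsection{Differential operators}
For $\Lambda\in\Pic Y\otimes\CC$, let $\cD_\Lambda$ be the sheaf of monodromic differential operators with centre $\cO(\fm)$ whose fibre at $\lambda$ is twisted by $\frac12K_Y+\Lambda+\lambda$. Its Rees algebra microlocalizes to a graded quantization $\cO_\hbar$ of $M$, in which the point of $\fm$ is $m=\hbar\lambda$.

Let $\kappa_\Lambda\in\HH^2(M/\fm)$ be the class of $\cO_\hbar/\hbar^2$. It has weight $-1$. Up to universal constants, its components in $H^0(\wedge^2T)\oplus H^1(T)\oplus H^2(\cO)$ are $\omega^{-1}$, $\omega^{-1}c_1(\Lambda)$ and $0$. Indeed, for $\Lambda=0$ the middle component vanishes because operators on half-densities have an anti-involution.

Over $\cB^1$, the group $\cG\times\ck\cG$ acts on sheaves by $F\mapsto a^*F\otimes\xi$, so its Lie algebra maps to $\HH^1$. For $f\in\cO(\cB)$ the Gerstenhaber bracket is
\begin{equation}\label{bracket}
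[\kappa_\Lambda,f]=(X_f,\ \epsilon\,\phi_\Lambda(X_f)),
\end{equation}
with a universal sign $\epsilon$. To check the coefficient, note that tensoring with $N$ takes $\kappa_\Lambda$ to $\kappa_{\Lambda+N}$ and $(a,0)$ to $(a,\epsilon\phi_N(a))$. The second entry of \eqref{bracket} is the obstruction to lifting $f$ modulo $\hbar^2$.

\section{The Fourier--Mukai transform}\label{s3}
Let $\Phi\colon D(\ck M)\to D(M)$ be the functor with kernel $P$. In this section we prove that it is an equivalence.

\subsection{A criterion}

\begin{prop}\label{crit}
Suppose that $P$ is flat over both factors above an open set containing $\cB^1$. Then $\Phi$ is an equivalence above this open set.
\end{prop}

\begin{proof}
Let $Q$ be the perfect complex on $\ck M\times_\fm\ck M$ with fibres $\RHom_{M_m}(P_y,P_{y'})$. It has amplitude $[0,2n]$, and $Q[2n]$ is the kernel of $\Phi^R\Phi$. Let $\Sigma$ be its support.

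\emph{Step 1: the fibre $\Sigma_y$ over $y\in\ck M_b$ has dimension at most $\delta(b)$.}
Let $e(y)\in\Pic(\cG_b^0)_\QQ$ be the class of $\cP|_{\cG^0_b\times y}$. If $(y,y')\in\Sigma$, apply \eqref{equiv} to a nonzero Ext group and take determinants. This gives $e(y)=e(y')$.

For $a\in\ck\cG^0_b$, the difference $e(ay)-e(y)$ does not depend on $y$. Compute it on a closed orbit $O$ in the coarse space. This orbit is an abelian variety of dimension at least $n-\delta(b)$. Let $N$ be ample. By \eqref{equiv}, $\psi^*(e(ay)-e(y))$ is a nonzero multiple of the pullback of $\phi_N(a)\in\Pic^0O$. The map $\Pic^0O\to\Pic(\ck\cG_b^0)_\QQ$ has countable kernel. So the difference vanishes only on countably many subvarieties of dimension at most $\delta(b)$. Thus the action map $\ck\cG^0_b\times\Sigma_y\to\ck M_b$ has fibres of dimension at most $\delta(b)$, and the claim follows.

\emph{Step 2.} By Step 1 and \eqref{sard}, $\dim\Sigma\le\dim\ck M$. The inequality is strict on the part where $y$ or $y'$ is not regular, or where $b$ lies over a wall. So $\Sigma$ has codimension at least $2n$. By the acyclicity lemma (see \cite[\S5]{BM}), $Q[2n]$ is a Cohen--Macaulay sheaf of pure codimension $2n$, and $\Hom(P_y,P_{y'})\ne0$ on $\Sigma$.

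At a general point of any component of $\Sigma$, the sheaves $P_y$ and $P_{y'}$ are therefore line bundles on a connected reduced fibre. They are numerically trivial by \eqref{equiv}, as $\pi_0\ck\cG_b$ is finite. A nonzero map between them is an isomorphism.

\emph{Step 3.} Let $\Sigma'$ be a component other than the image of the diagonal. By Step 2 and Lemma \ref{Pnodal}, it lies over $\cB\smallsetminus\cB^1$. So it meets the diagonal in codimension at least $2$. The support of a Cohen--Macaulay sheaf is locally connected in codimension one. Hence all such components are disjoint from the diagonal.

On the other hand, a general nonempty fibre $\Sigma'_y$ has positive dimension, and $P_{y'}$ is generically constant on it. So the square of one of its components lies in $\Sigma$. This square meets the diagonal without being contained in it, a contradiction.

The unit $\Delta_*\cO\to Q[2n]$ is thus a map of Cohen--Macaulay sheaves with the same support. It is generically an isomorphism \cite{Mu2}. Over $\cB^1$ its target is a line bundle on the diagonal, and the unit vanishes nowhere because $P_y\ne0$. So it is an isomorphism, and $\Phi$ is fully faithful. By symmetry the dual functor is fully faithful too. Hence the image of $\Phi$ generates.
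\end{proof}

In particular, $\Phi$ is an equivalence over $\cB^1$. There its inverse has kernel $P^\vee[n]$.

\subsection{Good bundles}
Spread all of the above out over a finitely generated subring of $\CC$. In this subsection and the next we work with a reduction over $\overline{\mathbb F}_p$, for $p$ large.

\begin{definition}
A vector bundle $E$ on a geometric fibre $M_b$ of $M^1$ is \emph{good of slope} $s\in\QQ$ if:
\begin{enumerate}
\item for some $k>0$, it is fixed by $(ka,-ks\phi_L(a))$ for all $a\in\cG_b$;
\item when $M_b$ is singular, the set of $h\in\cG_b\times\ck\cG_b$ with $\Hom(E,hE)\ne0$ contains no coset of the maximal torus.
\end{enumerate}
\end{definition}

Given (1), condition (2) is equivalent to:
\begin{enumerate}
\item[(2$'$)] the set of $\xi\in\ck\cG_b$ with $H^0(\End E\otimes\xi)\neq0$ contains no coset of $\Gm$.
\end{enumerate}
Tensoring with a line bundle preserves goodness and adds its level to the slope.

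\begin{lem}\label{good}
Let $R$ be a discrete valuation ring over $\cB^1$, with generic point in $\cB^0$. Let $E$ be a vector bundle on $M_R$ whose fibres are good of slope $s\ne0$. Then $\Phi^{-1}E$ is a shifted vector bundle whose fibres are good of slope $-1/rs$. The same holds for $\Phi$.
\end{lem}

\begin{proof}
The transform intertwines the actions of $\cG_b\times\ck\cG_b$, so only local freeness needs proof. On an abelian variety, a semi-homogeneous bundle with $\chi\ne0$ has cohomology in a single degree, by \cite{Mu1} and Mumford's index theorem. This settles smooth fibres.

Let $M_b$ be singular. The sheaf $R^1\tau_*\mathsf n^*\End E$ on $A_b$ is homogeneous. If it is nonzero, some twist of it by $\Pic^0A_b$ has nonzero $H^{n-1}$. Then $H^n(M_b,\End E\otimes\xi)\ne0$ for all $\xi$ in a coset of $\Gm$. By Serre duality this contradicts (2$'$).

Hence the degrees of the summands of $\mathsf n^*E$ on a ruling differ by at most one. For singular $y$, write $P_y=\mathsf n_*N$. Then $R\tau_*(\mathsf n^*E\otimes N)$ is a vector bundle in a single degree. It is semi-homogeneous by (1). Its Euler characteristic equals that of the generic fibre of $E$, which is nonzero. So $R\Gamma(E\otimes P_y)$ lies in one degree, and $\Phi^{-1}E$ is a shifted vector bundle near the singular points of $\ck M_b$. The locus where this holds is open and $\ck\cG_b$-invariant, so it is the whole fibre.
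\end{proof}

\subsection{Bundles from quantization}
Let $\widehat\cB$ be the spectrum of the completed local ring of $\cB$ at the origin, and let $\widehat M$ be the base change of $M$. Put $\slp E=c_1(E)/\on{rk}E$. The sign $\equiv$ denotes numerical equivalence on $\pi^{-1}(0)$.

\begin{prop}\label{azu}
Let $\Lambda\in\Pic Y$ be such that $\phi_\Lambda$ has degree prime to $p$. There is a vector bundle $E$ of rank $p^n$ on $\widehat M$ with $\slp E\equiv\Lambda/p$, whose fibres over points of height at most one are good.
\end{prop}

\begin{proof}
We regard the given reduction as a Frobenius twist, and drop the twist from the notation. Let $\cB'$ be the base change of $\cB$ along $\fm\times\mathbb A^1\to\fm$, $(m,\hbar)\mapsto m^p-\hbar^{p-1}m$. By quantum Hamiltonian reduction \cite[\S4]{BFG}, the Rees algebra of $\cD_\Lambda$ gives a locally free algebra $\cA_\Lambda$ on $M\times_\cB\cB'$. It is Azumaya of rank $p^{2n}$ for $\hbar\ne0$. At $\hbar=0$ it is $\Fr_*\cO$, where $\Fr$ is the Frobenius relative to $\fm$. The line bundle $\Lambda$ gives an $(\cA_\Lambda,\cA_0)$-bimodule. It is a Morita equivalence for $\hbar\neq0$, and it is $\Fr_*\Lambda$ at $\hbar=0$. We identify $\widehat\cB$ with the completion of $\{\hbar=1\}$ at the origin.

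\emph{Step 1: $\cA_0$ splits on $\widehat M$.}
Since $\widehat M$ is regular, it is enough to split it at the generic point. A $1$-form $\vartheta$ defines a Brauer class $[\vartheta]$, additively and functorially \cite{BeB}. The class of $\cA_0$ is that of the Liouville form. The latter depends on a trivialization of the $T^S$-torsor, but only through terms $m_i\,d\log f$, whose classes split on $\cB'$.

Let $\widetilde X\to\cB$ be the cameral curve. Modifying the Kostant section by coroots $\nu_i$ at $k$ points gives a dominant rational map $\widetilde X^k\dashrightarrow M$ over $\cB$. By a residue computation, the Liouville form pulls back to the sum of a regular form on $\cB$ and the forms $\pm\langle\nu_i,\mathrm{taut}\rangle$ on the factors. This map has a multisection of degree independent of $p$. So it suffices to split $[\langle\nu,\mathrm{taut}\rangle]$ over $\widehat\cB$.

Near $S$, write the form as $f\,d\log z$. Its class splits on the \'etale cover $u^p-u=f$. This cover has a section over the preimage of $S$, which is finite over $\widehat\cB$. Hence the algebra extends to an Azumaya algebra on the proper curve $\widetilde X_{\widehat\cB}$. It splits on the closed fibre. The splitting lifts because $H^2$ vanishes on a curve, and it is algebraizable.

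\emph{Step 2: the slope.}
Let $\cA_0=\End E_0$. The anti-involution gives $\cA_0^{\rm op}\simeq(-1)^*\cA_0$, and $-1\in\Gm$ acts trivially on numerical classes. So $2\slp E_0$ is numerically a line bundle. So is $p^n\slp E_0$. After a twist we may assume $\slp E_0\equiv0$.

Let $E$ be the image of $E_0$ under the Morita equivalence. On $\pi^{-1}(0)$, the bundles $E\otimes E_0^*$ and $\End E_0$ degenerate to $\Fr_*\Lambda$ and $\Fr_*\cO$. Since $\slp\Fr_*\Lambda-\slp\Fr_*\cO=\Lambda/p$, we get $\slp E\equiv\Lambda/p$.

\emph{Step 3: behaviour near $\hbar=0$.}
Let $b$ be a point of $\{\hbar=0\}$ over $\cB^1$. Represent $R\pi_*\cA_\Lambda$ near $b$ by a minimal complex. Its first differential is divisible by $\hbar$, because $\pi_*\cO=\cO$ universally. By \eqref{bracket}, the quotient is given at $b$ by $f\mapsto\pm\phi_\Lambda(df)$ on the Frobenius neighbourhood of $b$. Since $\phi_\Lambda$ is \'etale, its kernel consists of constants. So $h^0(\cA_\Lambda)=1$ on all nearby fibres with $\hbar\ne0$.

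Next, $H^0(M_b,\Fr_*\cO\otimes\xi)$ vanishes unless $\Fr^*\xi$ is trivial, which holds for finitely many $\xi$. So (2$'$) holds for $\cA_\Lambda$ at $b$. It is an open condition, because $\ck\cG_b/\Gm$ is proper.

Consider the set in $\{\hbar\neq0\}$ where $h^0=1$ or (2$'$) fails. It is conic, and its closure meets $\{\hbar=0\}$ only over $\cB\smallsetminus\cB^1$. So it has codimension at least $2$. Thus over points of height at most one, $E$ is simple and satisfies (2$'$).

\emph{Step 4: condition (1).}
On a smooth fibre, all cohomology of $\Fr_*\cO\otimes\xi$ vanishes for all but finitely many $\xi$. By semicontinuity, the Fourier transform of $\End E$ on the generic fibre has finite support. So $\End E$ is homogeneous there. By \cite[Theorem 5.8 and \S6]{Mu1}, a simple bundle with this property is semi-homogeneous and satisfies (1).

Now localize at a point of height one, and let $h(a)$ be the element in (1). The spaces $\Hom(E,h(a)E)$ are nonzero for generic $a$. At the origin of the special fibre the space is one-dimensional. So they form a line bundle near that origin, and a generator is an isomorphism nearby. Hence (1) holds on the special fibre.
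\end{proof}

\subsection{Flatness}
We return to characteristic zero.

\begin{thm}\label{FM}
The sheaf $P$ is flat over both factors, and $\Phi$ is an equivalence.
\end{thm}

\begin{proof}
We show that $V=\pr_{1*}(P\otimes N)$ is locally free whenever $N$ is a line bundle twisted by a sufficiently high power of an ample one. This implies flatness over $M$. Indeed, by Serre vanishing and Lemma \ref{codim}(2), a nonzero $\on{Tor}_1(P,\CC_z)$ would contribute to $\on{Tor}_1(V,\CC_z)$ for some such $N$. The theorem then follows by symmetry and Proposition \ref{crit}.

Suppose that $V$ is not locally free. Its non-free locus is conic, so it contains a point $z$ of $\pi^{-1}(0)$. This locus is $\cG^0$-invariant by \eqref{equiv}. On $M\times_\cB M$, let $\cK$ be the reflexive hull of $\pr_{13*}(P\otimes N\otimes P^\vee)$. By \eqref{equiv}, its restriction to $M\times_\cB\cG^0$ is the pullback of $V$ under $(y,a)\mapsto a^{-1}y$. So $\cK$ is not free at the generic point of $\{z\}\times\cG^0_0$. It is therefore not flat over the first factor there, nor at $(z,0)$. Thus, among the sheaves
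\[\mathcal T_j=\on{Tor}_j^{\cO_M}(\cK,\CC_z)\quad\text{on }\pi^{-1}(0),\]
the sheaf $\mathcal T_1$ is nonzero at the Kostant point. Spread out $\cK$, $z$ and the $\mathcal T_j$ as well.

Let $k$ be the level of $N$, and write $\slp V=-(L+\zeta)/kr$ with $\zeta\in\fm_\QQ$. Let $H=L+\eta$ be an ample $\QQ$-class, and fix a sufficiently divisible integer $\ell>0$. By Dirichlet's theorem there are arbitrarily large primes
\[p=d\ell kr-1,\qquad d\in\ZZ.\]
Put $\Lambda=-d\ell(L+\eta+\zeta)$. Then $\phi_N\phi_\Lambda=-(p+1)$, so Proposition \ref{azu} gives a bundle $E$. Over $\cB^1$, set
\[F=\Phi(N^{-1}\otimes\Phi^{-1}E).\]
By two applications of Lemma \ref{good}, $F$ is a shifted vector bundle outside codimension $2$.

On the generic fibre, $E$ is a shift of the Pontryagin product of $V$ and $F$. For semi-homogeneous bundles with $\slp=s(L+\xi)$, this product adds the numbers $1/s$, adds the classes $\xi$, and multiplies Euler characteristics. The slope of $E$ is $-d\ell/p$, so the slope of $F$ is $d\ell$. Also $|\chi(V)|=1$ and $|\chi(E)|=(d\ell)^n\chi(L)$, so $F$ has rank one. Hence $F$ extends to a line bundle on $\widehat M$. Since $\Pic\widehat M$ injects into the Picard group of the generic fibre, the same rule gives $F\equiv d\ell H$.

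We claim that for large $p$,
\begin{equation}\label{van}
H^{>0}(\mathcal T_j\otimes F)=0\ \text{ for all }j,\qquad H^0(\mathcal T_1\otimes F)\ne0.
\end{equation}
Choose, in characteristic zero, a finite flat cover of $\pi^{-1}(0)$ by a projective scheme \cite{KV}. For large $p$, vanishing can be checked on this cover. The numerically trivial line bundles on its reductions form a bounded family \cite[XIII]{SGA}, so Serre vanishing is uniform in $p$. This gives the first claim. For the second, apply the same vanishing to the kernel of the restriction of $\mathcal T_1$ to the Kostant point, which has no automorphisms.

By \eqref{van}, $R\pr_{1*}(\cK\otimes F)$ is a sheaf near $z$, and its $\on{Tor}_1$ at $z$ is nonzero. It is reflexive, because $\cK$ is reflexive and $\pr_1$ is flat. Over the regular part of $M^1$, the sheaf $\cK$ is a shift of the kernel of $\Phi(N\otimes\Phi^{-1}(-))$. So this direct image agrees with $E$ outside codimension $2$, and hence everywhere near $z$. This is impossible, because $E$ is locally free.
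\end{proof}

\section{Quantization}\label{s4}
From now on $\cO_\hbar$ is attached to $\Lambda=cL$, and $\ck\cO_{\ck\hbar}$ to $\ck c\ck L$. Let $\cW$ be the ind-completion of the category of graded perfect $\cO_\hbar$-modules, with $\hbar$ inverted in the morphisms. It is linear over functions of $\lambda=m/\hbar$. Let $\cW^1$ be the same category for $M^1$.

\subsection{Deformation of the kernel}

\begin{thm}\label{quant}
Let $c\neq0$ and $\ck\hbar=c\hbar$. One of the kernels $P$, $P^\vee$ deforms to a graded $(\cO_\hbar,\ck\cO_{\ck\hbar})$-bimodule. It gives an equivalence $\Phi_v\colon\ck\cW\to\cW$ covering $\ck\lambda=\vk^{-1}v^{-1}\lambda/c$.
\end{thm}

\begin{proof}
By Theorem \ref{FM}, $\on{Ext}^2(P,P)=\HH^2(M/\fm)$. The obstruction at order $\hbar^k$ has weight $-k$. By Lemma \ref{codim}(2), the twisted sectors do not contribute to $\HH^2$.

We compute the negative weights. By Koll\'ar's theorem \cite{Ko}, $R^2\pi_*\cO$ is torsion free. Over $\cB^1$ it is $\wedge^2\Lie\ck\cG$, and the fields $X_f$ have positive weights. So $H^2(\cO)$ has positive weights.

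The form $\omega$ identifies $H^q(\wedge^iT)_k$ with $H^q(\Omega^i)_{k+i}$. For $q\le1$, restriction to $\tT Y^{st}$ is injective. There the weights are nonnegative, and the part of weight zero is $H^q(Y^{st},\Omega^i)$. By Lemma \ref{codim}, $H^1(Y^{st},\CC)=0$ and $H^2(Y^{st},\CC)=\Pic Y\otimes\CC$. We conclude that
\begin{equation}\label{weights}
H^0(T)_{<0}=0,\qquad \HH^2_{\le-2}=0,\qquad \HH^2_{-1}=H^0(\wedge^2T)_{-1}\oplus\omega^{-1}c_1(\Pic Y\otimes\CC).
\end{equation}

So only the first obstruction remains. By \cite{To} it is $o=\kappa_{cL}-c\,\Phi_*\ck\kappa_{\ck c\ck L}$. Over $\cB^0$, the map $\Phi_*$ takes $(a,\xi)\in\Lie\ck A\oplus\Lie A$ to $\pm(\xi,-a)$ \cite{Mu2}. The sign changes when $P$ is replaced by $P^\vee$. By \eqref{pol} and \eqref{bracket},
\[c\,\Phi_*[\ck\kappa_{\ck c\ck L},f]=\pm c\,(\epsilon\ck crX_f,\,-\phi_LX_f)=\mp\epsilon\,[\kappa_{cL},f].\]
So for one of the two kernels, $[o,f]=0$ over $\cB^0$ for all $f\in\cO(\cB)$.

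The bivector part of $o$ is then vertical. It is a section of $\wedge^2\Lie\cG$ of negative weight, so it vanishes. Thus $o=\omega^{-1}c_1(\Lambda)$, and $\Lambda$ has level zero because $[o,f]=0$. On $M^1$, the inversion $\iota$ fixes such a class. But $\iota$ commutes with $\Phi$ and negates both $\kappa_{cL}$ and $\ck\kappa_{\ck c\ck L}$. Hence $o=0$.

The deformed kernel gives an equivalence modulo each power of $\hbar$, because it does so modulo $\hbar$. It remains to pass to the limit and invert $\hbar$.
\end{proof}

\subsection{Rigidity}

\begin{lem}\label{rigid}
Let $c\notin\QQ$. Consider an invertible graded $\cO_\hbar$-bimodule on $M^1$ which is linear over $\cO(\fm)[\hbar]$. Suppose that modulo $\hbar$ it acts by a section $(a,\xi)$ of $\cG\times\ck\cG$. Then $a$ and $\xi$ are torsion. If both are zero, the bimodule is trivial.
\end{lem}

\begin{proof}
The element $(a,\xi)$ preserves $\kappa_{cL}$. So $c\,\phi_L(a)\pm\xi=0$ in $\Pic M\otimes\CC$. Since $c$ is irrational, both terms vanish.

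Let $(a,\xi)=0$. The first nontrivial term of the bimodule is a class $\eta\in\HH^1(M^1/\fm)$ of negative weight, and $[\kappa_{cL},\eta]=0$. By \eqref{weights} and the weights of $R^1\pi_*\cO$, we have $\eta\in H^1(\cB^1,\cO)$. By \eqref{bracket}, $\eta$ is killed by the derivatives along the fibres of $\cB\to\fm$. Now $H^1(\cB^1,\cO)$ is a D-module supported on $\cB\smallsetminus\cB^1$, and the support of such a section is a union of fibres. So $\eta=0$ by Lemma \ref{nodal}(1).
\end{proof}

Fix a sum $N_0$ of line bundles containing every character of every automorphism group, and an ample line bundle $H$ on the coarse space. An \emph{ample sequence} in $\cW$ consists of the quantizations $N_a$ of $N_0\otimes H^{k_a}$, where the $k_a$ increase rapidly. Let $\mathsf L$ be the full DG subcategory on these objects. Let $\mathsf R_0\subset\mathsf L$ consist of the scalars and the morphisms $N_a\to N_b$ with $a<b$. It is concentrated in degree zero.

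\begin{lem}\label{serre}
The functor $\mathsf L\otimes_{\mathsf R_0}-$ kills covariant modules with finite support, and $\mathsf L\otimes_{\mathsf R_0}\mathsf L=\mathsf L$. In particular, $\cW$ is a localization of the derived category of $\mathsf R_0$.
\end{lem}

\begin{proof}
Resolve a simple module by representable modules. This gives a complex of sums of the dual objects $N_b^*$. A coherent subsheaf of its cycles is covered by copies of $N_b^*$ for large $b$, and the covering maps are boundaries. So the complex is exact, which is the first claim. The second follows, because $\mathsf L(a,-)/\mathsf R_0(a,-)$ has finite support.
\end{proof}

Call an object $F$ of the heart of $\cW$ \emph{closed} if $\Hom(F',F)=\Hom_{\cW^1}(F',F)$ for every coherent $F'$ in the heart. Quantized vector bundles are closed, by Hartogs' theorem. The functor $\Phi_v$ takes an ample sequence to such bundles. By duality, $\Phi_v^{-1}$ takes the dual of an ample sequence to such bundles, with a common shift.

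\begin{lem}\label{unique}
Two functors $\ck\cW\to\cW$ are isomorphic if they become isomorphic in $\cW^1$ and take an ample sequence to closed objects. The same holds for the dual of an ample sequence, with a common shift, and after localization in $\lambda$.
\end{lem}

\begin{proof}
Restriction to $M^1$ is fully faithful on closed objects, and these have no negative Exts. So the two functors are isomorphic on $\mathsf R_0$. Apply Lemma \ref{serre}.
\end{proof}

\subsection{Comparison with D-modules}\label{comparison}
Let $U\subset Y$ be a quasi-compact open substack containing the image of $M$. Let $D(U)$ be the DG category of $\cD_{cL}$-modules on $U$. For a vector bundle $N$, let $\cD(N)$ be the induced module. It satisfies
\[\RHom(\cD(N),F)=R\Gamma(U,F\otimes N^*).\]
These objects are compact generators. They lie in the heart by Lemma \ref{codim}(1). Call a coherent module \emph{unstable} if its singular support is disjoint from $M$. A subscript $\lambda$ denotes localization at $\lambda\in\fm$.

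\begin{prop}\label{micro}
If every unstable module vanishes in $D(U)_\lambda$, then microlocalization $D(U)_\lambda\to\cW_\lambda$ is an equivalence.
\end{prop}

\begin{proof}
On coherent hearts the functor is exact and faithful. It is full on induced modules. Indeed, a homogeneous microlocal operator on $\tT Y^{st}$ is a differential operator on $Y^{st}$, and it extends to $U$ by Lemma \ref{codim}(1). On both sides, every coherent object is a quotient of an induced module. So the hearts are equivalent.

In both categories, a class in $\on{Ext}^{>0}(\cD(N),F)$ dies on a cover by another induced module. In $D(U)$ this follows from the resolution property of $U$, and in $\cW$ from Serre vanishing. So on both sides the Ext groups are those of the heart.
\end{proof}

For a one-parameter group $\beta$ of automorphisms of a point, let $\wt_\beta$ be the corresponding linear form on $\Pic\otimes\CC$. We only use $\beta$ conjugate to multiples of fundamental coweights. On $\fm$, the form $\wt_\beta$ is then proportional to one of the forms \eqref{forms}.

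\begin{lem}\label{nounst}
There is a finite set of such $\beta$, depending only on $U$, with the following property. If $\wt_\beta(cL+\lambda)\notin\QQ$ for all of them, then the hypothesis of Proposition \ref{micro} holds.
\end{lem}

\begin{proof}
Choose an open finite union of HN strata containing $T^*U$, and a quasi-compact $U'$ containing its image. For each connected unstable stratum, take a $\beta$ which is central in its Levi subgroup.

Let $F\ne0$ be unstable. We may specialize $\lambda$ to a field-valued point and extend $F$ to $U'$. Some stratum meets $\Sing F$ in a nonempty open subset. Since $\Sing F$ is closed, it contains a point $\xi$ of the centre of this stratum. The connected centre $Z$ of the Levi subgroup fixes $\xi$.

Write $U'=V/GL_N$ and lift $\xi$ to $T^*V$. A generic dominant cocharacter of $Z$ splits the tangent space at $\xi$ as $T^-\oplus T^0\oplus T^+$. Let $\mathfrak o\subset T^-$ be the negative part of the tangent space to the orbit. Near $\xi$, the stratum is swept out by orbits of attracted points, and it lies in the zero set of the moment map. Hence
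\[T_\xi\Sing F\subset T^0\oplus\mathfrak l,\qquad\mathfrak l=\mathfrak o\oplus(T^+\cap\mathfrak o^\perp).\]
The subspace $\mathfrak l$ is Lagrangian in $T^-\oplus T^+$. Choose $Z$-homogeneous Darboux coordinates $y_i,z_i$ on $T^-\oplus T^+$ with $\mathfrak l=\{z=0\}$.

Complete the Rees module of $F$ at $\xi$, and form the Koszul complex of the commuting elements $y_i$. Its homology is finitely generated over the formal Weyl algebra of $T^0$. The vector field of $\beta$, multiplied by $\hbar$, has the form $\sum a_iy_iz_i+a\hbar$ with $a\in\QQ$. So it acts on each weight space of the homology by a rational multiple of $\hbar$. By twisted equivariance, it also acts by an irrational multiple. Thus $\hbar$ kills the homology.

It follows that the Koszul complex of the $y_i$ on $\on{gr}F$ has Euler characteristic zero at the generic points of $\Sing F\cap\{y=0\}$. The ideal of $\Sing F$ contains functions with linear parts $z_i$. By Gabber's theorem, their Hamiltonian fields are tangent to $\Sing F$. So the $y_i$ are a system of parameters at those generic points. The Euler characteristic is then a multiplicity, hence positive. This is a contradiction.
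\end{proof}

\section{Intertwining functors}\label{s5}

\subsection{Recollections}\label{recoll}
For a component and a parameter $\Lambda=cL+\lambda$, let $\cC(\Lambda)$ be the category of $\cD_{cL}$-modules on the whole component, localized at $\lambda$. Tensoring with a line bundle $\mu$ of level zero identifies $\cC(\Lambda)$ with $\cC(\Lambda+\mu)$.

The extended affine Weyl groups at the points of $S$ act on parameters. Translations act by $t_\nu(L+\lambda)=L+\lambda+\vk\nu$. Elements of length zero act by isomorphisms between components.

A simple reflection $s$ defines a $\mathbb P^1$-fibration. Let $\alpha_s$ be the degree on its fibres. The direct image of $\cD_{cL}$ is $\mathcal U\otimes_{\cO(\fm)^s}\cO(\fm)$, where $\mathcal U$ is locally the tensor product of $U(\mathfrak{sl}_2)$ and a ring of monodromic differential operators. Localization theory \cite{BB,BG} gives the following.
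\begin{itemize}
\item If $\alpha_s(\Lambda)\ne0$, direct image followed by localization is an equivalence $I_s\colon\cC(\Lambda)\to\cC(s\Lambda)$. These functors satisfy $I_s^2=1$ and the braid relations, so they define functors $I_w$.
\item If $\alpha_s(\Lambda)\notin\ZZ$, then $I_s$ is exact and $I_s(F\otimes N)=I_s(F)\otimes sN$.
\item If $\alpha_s(\Lambda)\in\ZZ$, there is a self-adjoint wall-crossing functor $\Theta_s$ on $\cC(\Lambda)$. To define it, twist locally on the base so that $\alpha_s=0$, take the direct image, and localize from $\mathcal U$. It is an extension of the identity and $I_s^+$, and also of the identity and $I_s^-$. Here $I_s^\pm$ is $I_s$ computed after any twist which makes $\pm\alpha_s>0$, followed by the twist back to $\Lambda$.
\end{itemize}

By Lemma \ref{nodal}(2), the corresponding Grothendieck--Springer map is finite of degree $2$ on $M^1$. There we have $\cO_\hbar=\mathcal U_\hbar\otimes_{\cO(\fm)^s}\cO(\fm)$. So $I_s$ acts on $\cW^1$ through an involution of $\cO_\hbar$ which is trivial along the divisor $\alpha_s=0$. The bimodule of $\Theta_s$ is obtained by gluing those of the identity and of $I_s$ along this divisor.

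A symplectic automorphism of $M^1$ over $\cB$ commutes with $\cG$, so it is a translation. Therefore, modulo $\hbar$, each $I_w$ acts on $M^1$ by an element of $W^S$ followed by a translation.

\subsection{Blocks}\label{blocks}
Decompose $D_{c,\lambda}(\Bun'_G)$ by connected components and by characters of $Z(G)$. A line bundle makes the character trivial, and a translation takes the component to $Y$. So the blocks are the categories of twisted modules on $Y$ with parameters
\[cL+\lambda+\mu-c\vk\nu,\qquad\mu\in(\rho+X^*(T))^S,\quad\nu\in(\ck\rho+X_*(T))^S.\]
There is one block for each class of $\sum\mu_x$ modulo roots and each class of $\sum\nu_x$ modulo coroots. The shift by $\rho$ comes from half-densities, and the shift by $\ck\rho$ from the degree of $Y$. We call $\nu$ the \emph{height}.

The map $\lambda\mapsto\vk^{-1}\lambda/c$ acts on these coordinates by
\begin{equation}\label{rot}
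(\ck\mu,\ck\nu)=(-\nu,\mu).
\end{equation}
So it is a bijection between the blocks for $G$ and the blocks for $\ck G$.

Say that a bundle has a \emph{large gap} if some simple root takes a value greater than $2g-2+|S|$ on its HN type. Then the parabolic bundle reduces to the corresponding maximal Levi subgroup. The fundamental coweight gives a group $\beta$ of automorphisms. Its weights are $\ge0$ on infinitesimal automorphisms and $\le0$ on deformations. The number $\wt_\beta(L)$ is negative, and it tends to $-\infty$ with the gap. Every object of $\cC(\Lambda)$ has zero fibre at this point unless $\wt_\beta(\Lambda)\in\QQ$.

\begin{proof}[Proof of Theorem \ref{generic}]
The hypothesis is symmetric in $G$ and $\ck G$. It implies that no $\wt_\beta$ is rational on the parameter of a block. By the last remark, Lemma \ref{nounst} and Proposition \ref{micro}, each block is a fibre of $\cW$. Apply Theorem \ref{quant} and \eqref{rot}.
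\end{proof}

\subsection{Quotients}
From now on $c\notin\QQ$ and $\lambda=0$. Fix a block. Let $\cC$ be the corresponding category $\cC(cL+\mu_0)$ on the original component, so that the height is zero. It is linear over a local ring $\mathsf O$, and the block is its closed fibre.

At height $\nu$, the number $\wt_\beta(\Lambda)$ is rational only if
\begin{equation}\label{reson}
\wt_\beta(L)=\wt_\beta(\vk\nu).
\end{equation}
This bounds the large gaps. So $\cC(\Lambda)=D(U)_\lambda$ for a quasi-compact $U$ which depends only on $\nu$.

A \emph{chamber} is a connected component of the dominant cone of $\fm_{\mathbb R}$ with the walls removed. We identify the chambers for $G$ and $\ck G$ by $\vk$. A point of a chamber is \emph{deep} if it is far enough from every wall.

Let $\nu$ be a height of our block which is deep in a chamber $C$. The element $t_{-\nu}$ is minimal in its coset modulo $W^S$. So $I_{t_{-\nu}}$ is a product of non-integral intertwining functors. Fix a quasi-compact $U_0\subset Y$ containing the image of $M$ and all bundles without a large gap. Since $\nu$ is deep, \eqref{reson} fails for the finitely many $\beta$ of Lemma \ref{nounst}. So at this height $D(U_0)_\lambda=\cW_\lambda$, whatever $\mu$ is. We obtain an exact quotient functor
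\[q_C\colon\cC\to\cQ_C:=\cW_{\mu_0-c\vk\nu},\qquad F\mapsto(I_{t_{-\nu}}F)|_{U_0}.\]

It does not depend on $\nu$. Indeed, choose generators $e$ of the lattice of translations. There is a quasi-compact $U_1$ such that $(I_{t_{\pm e}}F)|_{U_0}$ depends only on $F|_{U_1}$. At deep heights, $U_1$ and $U_0$ give the same category. So the $I_{t_{\pm e}}$ descend to exact equivalences between the quotients.

\begin{lem}\label{window}
Let $N$ be a line bundle of any level whose $\fm$-component is sufficiently deep in $C$. Then $\cD(-N)$ is left orthogonal to $\ker q_C$, and $\cD(N)$ is right orthogonal to it.
\end{lem}

\begin{proof}
Apply $I_{t_{-\nu}}$, and put $N'=t_{-\nu}N$. We must show that $R\Gamma(U,F\otimes N')=0$ if $F$ is supported outside $U_0$.

Stratify $U\smallsetminus U_0$ by finitely many smooth gerbes. We may assume that $F$ is the direct image from one of them. Let $\beta$ come from a large gap there. We may assume \eqref{reson}, since otherwise $F=0$. As a quasi-coherent complex, $F$ is filtered by its $!$-restriction tensored with the determinant and the symmetric powers of the normal bundle. The weight of $\beta$ on the restriction is fixed by the twisting. So the weights of $F$ are bounded above, independently of $F$.

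Let $\mu$ be the $\fm$-component of $N$. By \eqref{reson}, $\wt_\beta(N')=\wt_\beta(\mu)$. This has the sign of $\wt_\beta(\vk\nu)=\wt_\beta(L)$, which is negative. So all weights of $F\otimes N'$ are negative when $\mu$ is deep. Since $\beta$ has nonnegative weights on the automorphism groups, the cohomology vanishes.

The second claim is the Verdier dual of the first one at level $-c$.
\end{proof}

Thus the adjoints $q_C^L$ and $q_C^R$ take compact objects to compact objects.

\subsection{Generation}
For a word $\mathbf s$ in the simple reflections of $W^S$, let $\Theta_{\mathbf s}$ be the corresponding product of wall-crossing functors on $\cC$. For $v\in W^S$, let $I_v^+$ and $I_v^-$ be $I_v$ computed after a regular dominant and a regular antidominant twist. By Section \ref{recoll}, $\Theta_{\mathbf s}$ has a finite filtration by the $I_v^+$, and another by the $I_v^-$.

\begin{prop}\label{gen}
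The images of the functors $\Theta_{\mathbf s}q_C^L$ generate $\cC$. So do the images of compact objects under the $\Theta_{\mathbf s}q_C^R$.
\end{prop}

\begin{proof}
The second claim is dual to the first. Let $\mathcal N$ consist of the objects killed by every $q_C\Theta_{\mathbf s}$. It is stable under the $I_s^\pm$. We must show that $\mathcal N=0$.

Consider triples $(w,F,\mathcal E)$ of the following kind. The element $w$ lies in the affine Weyl group and is minimal in $wW^S$. The object $F$ lies in $\mathcal N$. Finally, $\mathcal E$ is a field-valued point at which $I_wF$ has a nonzero fibre. If $\mathcal N\ne0$, a triple exists.

Let $s$ be a simple affine reflection. Let $\mathcal E'$ be the generic point of the line of type $s$ through $\mathcal E$. Then $I_wF$ or $I_sI_wF$ has a nonzero fibre at $\mathcal E'$; in the integral case, $I_s$ means $I_s^+$. Indeed, the sections of a $\delta$-module on $\mathbb P^1$ form a Verma module, and its highest weight determines the parameter. So a nonzero object and its image under $I_s$ cannot both be supported at closed points.

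By Deodhar's lemma, either $sw$ is minimal, or $sw=ws'$ for a simple $s'\in W^S$. In the second case $I_sI_wF=I_wI^\pm_{s'}F$. In both cases $\mathcal E'$ belongs to a triple.

By iteration, the generic point of an arbitrarily large Schubert cell of modifications of $\mathcal E$ belongs to a triple. By uniformization \cite{DS}, we can make this point stable. The functors $I_w$ and $q_C$ are exact. So we obtain an object $F$ of the heart, killed by all $q_C$, such that $I_wF$ is nonzero on the stable locus.

Choose a section $\sigma$ of a multiple $H$ of $L+\theta$ which is nonzero at a point of the support. The locus $\sigma\ne0$ has an affine coarse space. So $I_wF\otimes N$ has a nonzero section on it for some line bundle $N$. After multiplication by $\sigma^k$, this section extends to $U$. Therefore
\[\Hom\bigl(\cD(-w^{-1}N-k\,w^{-1}H),F\bigr)\ne0\qquad\text{for }k\gg0.\]
The $\fm$-component of $w^{-1}H$ is dominant, because $w$ is minimal. It lies on no wall, by the choice of $\theta$. This contradicts Lemma \ref{window}.
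\end{proof}

\section{Gluing}\label{s6}
Let $\ck\cC$ be the category attached to the block which corresponds to ours under \eqref{rot}.

\subsection{Equivalences between the quotients}
Transport $\cC$ to $Y$ by non-integral intertwining functors, and restrict to $M^1$. Do the same for $\ck\cC$. The functor $\Phi_1$, twisted by line bundles on both sides so that the parameters match, identifies the two targets. Call the common target $\cZ$. We get functors
\[\cC\xrightarrow{\ \res\ }\cZ\xleftarrow{\ \res\ }\ck\cC,\]
which factor through every $\cQ_C$ and every $\ck\cQ_C$.

For a simple $s\in W^S$, the functors $I_s^\pm$ and $\ck I_s^\pm$ induce the same autoequivalence $s$ of $\cZ$. Indeed, they act in the same way on parameters. By Lemma \ref{rigid}, their reductions modulo $\hbar$ differ by a torsion section. Both are trivial along $\alpha_s=0$, so this section is zero, and the lemma applies again. It follows that $\Theta_s$ and $\ck\Theta_s$ also agree on $\cZ$.

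Let $C,C'$ be chambers and let $v\in W^S$. Twist $\Phi_v$ by line bundles on both sides, so that it maps $\ck\cQ_{C'}$ to $\cQ_C$. This is possible by \eqref{rot}. By Lemma \ref{rigid}, we can correct the two line bundles by torsion so as to get an equivalence
\begin{equation}\label{PhiC}
\Phi^v_{C,C'}\colon\ck\cQ_{C'}\to\cQ_C,\qquad\res\circ\Phi^v_{C,C'}\simeq v\circ\res.
\end{equation}

This equivalence does not depend on the deep heights used. For a change of the height for $G$, note that the exact equivalences $I_{t_{\pm e}}$ preserve closed objects, and apply Lemma \ref{unique}. For a change of the height for $\ck G$, apply the same argument to the inverse functors.

The next proposition expresses the gluing functors of both categories through these same equivalences.

\begin{prop}\label{glue}
On compact objects,
\[q_C\,I_v^+\,q^L_{C'}\,\Phi^1_{C',C'}\simeq\Phi^v_{C,C'},\qquad
\ck q_{C'}\,\ck I^-_{v^{-1}}\,\ck q^R_C\,(\Phi^1_{C,C})^{-1}\simeq(\Phi^v_{C,C'})^{-1}.\]
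\end{prop}

\begin{proof}
Fix deep heights $\nu\in C$ and $\nu'\in C'$ for $G$, and a deep height in $C'$ for $\ck G$. Now let the parameter $\lambda$ vary over $\fm$. The functors $\Phi^1_{C',C'}$ and $\Phi^v_{C,C'}$ are members of families $\Phi'$ and $\Phi''$ over $\fm$. For a large quasi-compact $U$, the functors $I_{t_{-\nu'}}$ and $I_{t_{-\nu}}I_v$, followed by microlocalization, give families
\[Q',Q''\colon D(U)\to\cW.\]
They are defined outside finitely many hyperplanes, and they preserve compactness.

Over the generic point of $\fm$, the functors $Q'$ and $Q''$ are exact equivalences. Put $\widetilde\Phi=Q'^{-1}\Phi'$ there. By Lemma \ref{unique} and \eqref{PhiC},
\begin{equation}\label{spread}
Q'\widetilde\Phi\simeq\Phi',\qquad Q''\widetilde\Phi\simeq\Phi''.
\end{equation}
The kernel of $\Phi'$ is perfect. So $\widetilde\Phi$ lies in the thick subcategory generated by finitely many functors $\RHom(\ck N_i,-)\otimes\cD(N_i)$, where $\ck N_i$ and $N_i$ are line bundles. These are compact objects of the functor category. Hence $\widetilde\Phi$, its presentation and \eqref{spread} all extend over a nonempty Zariski open subset of $\fm$.

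Choose a line bundle $\mu$ of level zero, deep in $C'$, such that $\mu_0+\mu$ lies in this open set. By \eqref{rot}, the shift by $\mu$ corresponds for $\ck G$ to a translation of the height by $\mu$. By Lemma \ref{rigid}, these two operations agree on $M^1$ for $\mu$ in a sublattice of finite index. We take $\mu$ in that sublattice. This is possible because its deep points in $C'$ are Zariski dense.

Localize \eqref{spread} at $\mu_0+\mu$, and untwist by $\mu$. The height for $\ck G$ is still deep in $C'$. So $\Phi'$ and $\Phi''$ become $\Phi^1_{C',C'}$ and $\Phi^v_{C,C'}$, while $Q'$ and $Q''$ become $q_{C'}$ and $q_CI_v^+$. The functor $\widetilde\Phi$ now takes values in the subcategory generated by the $\cD(N_i-\mu)$. By Lemma \ref{window}, this subcategory is left orthogonal to $\ker q_{C'}$. So the first isomorphism in \eqref{spread} gives $\widetilde\Phi\simeq q_{C'}^L\Phi^1_{C',C'}$, and the second gives the first formula.

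For the second formula, exchange $G$ and $\ck G$ and use the inverse equivalences. By \eqref{rot}, a deep dominant change of the height for $G$ is a deep \emph{antidominant} twist for $\ck G$. So we meet $\ck I^-$ instead of $I^+$, and the right orthogonality in Lemma \ref{window} instead of the left one.
\end{proof}

\subsection{Main theorem}
Call a pair of objects $(F,F')$ \emph{tight} if $\res F$ and $\res F'$ lie in the heart, $\RHom(F,F')$ is concentrated in degree zero, and
\[\Hom(F,F')\xrightarrow{\ \sim\ }\Hom_\cZ(\res F,\res F').\]
By the five lemma, tightness is stable under extensions in either argument. The equivalences \eqref{PhiC} preserve it. A pair of quantized line bundles with sufficiently ample ratio is tight, by the theorems of Serre and Hartogs.

\begin{proof}[Proof of Theorem \ref{main}]
Choose a sequence of chambers $C_a$ in which each chamber occurs infinitely often. Choose $N_a\in\ck\cQ_{C_a}$ as in an ample sequence, with rapidly increasing exponents. Put
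\[\ck F_a=\ck q^R_{C_a}N_a\in\ck\cC,\qquad F_a=q^L_{C_a}\Phi^1_{C_a,C_a}N_a\in\cC.\]
By Proposition \ref{gen}, the objects $\ck\Theta_{\mathbf s}\ck F_a$ and $\Theta_{\mathbf s}F_a$ are compact generators of $\ck\cC$ and $\cC$. Their images in $\cZ$ are identified.

\emph{Step 1: tightness.}
Let $a<b$, and write $C=C_a$, $C'=C_b$. By Lemma \ref{window}, $\ck F_a$ is a sum of modules $\cD(N)$ with $N$ deep dominant. The functor $\ck I_v^-$ takes these to modules induced from line bundles. So, if the exponents increase fast enough, the pairs
\begin{equation}\label{pairs}
(\ck q_{C'}\ck I_v^-\ck F_a,\ N_b),\qquad v\in W^S,
\end{equation}
are tight. By adjunction, so are the pairs $(\ck I_v^-\ck F_a,\ck F_b)$.

On the other side, adjunction and the two formulas of Proposition \ref{glue} give
\begin{align*}
\RHom(F_a,I_v^+F_b)&=\RHom(\Phi^1_{C,C}N_a,\ \Phi^v_{C,C'}N_b)\\
&=\RHom(\ck q_{C'}\ck I^-_{v^{-1}}\ck F_a,\ N_b).
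\end{align*}
These identifications are compatible with $\res$. So $(F_a,I_v^+F_b)$ is tight by \eqref{pairs}.

The functors $\Theta_s$ are self-adjoint, compatibly with $\res$, and their products are filtered by the $I^\pm_v$. Hence for $a<b$ and all words $\mathbf s,\mathbf s'$, both pairs $(\Theta_{\mathbf s}F_a,\Theta_{\mathbf s'}F_b)$ and $(\ck\Theta_{\mathbf s}\ck F_a,\ck\Theta_{\mathbf s'}\ck F_b)$ are tight.

\emph{Step 2: a common presentation.}
Let $\mathsf R$ be the $\mathsf O$-linear category with objects $(a,\mathbf s)$. Its morphisms are the scalars, together with $\Hom_\cZ(\res\Theta_{\mathbf s}F_a,\res\Theta_{\mathbf s'}F_b)$ for $a<b$. Let $\mathsf E$ be the full DG subcategory on our generators, either in $\cC$ or in $\ck\cC$. By Step 1 there is a functor $\mathsf R\to\mathsf E$, which is a quasi-isomorphism on morphisms with $a<b$.

For each chamber $C$ and each word $\mathbf s$, take the categories of Lemma \ref{serre} for the sequence $(N_a)_{C_a=C}$. Let $\mathsf R_0\to\mathsf L$ be their disjoint union. We have compatible functors $\mathsf R_0\to\mathsf R$ and $\mathsf L\to\mathsf E$. The diagram $\mathsf L\leftarrow\mathsf R_0\to\mathsf R$ is the same for $G$ and $\ck G$.

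For each object $x$, the cone of $\mathsf R(x,-)\to\mathsf E(x,-)$ has finite support on each piece of $\mathsf R_0$. Lemma \ref{serre} gives $\mathsf L\otimes_{\mathsf R_0}\mathsf R=\mathsf E$. Therefore
\[\mathsf E\otimes_{\mathsf R}\mathsf M=\mathsf L\otimes_{\mathsf R_0}\mathsf M\]
for every covariant $\mathsf R$-module $\mathsf M$. So $\mathsf E$-modules form the full subcategory of those $\mathsf R$-modules whose restriction to $\mathsf R_0$ comes from $\mathsf L$.

This description is the same for the two choices of $\mathsf E$. It identifies the dual categories of $\cC$ and $\ck\cC$, and hence gives an $\mathsf O$-linear equivalence $\cC\simeq\ck\cC$. The equivalence commutes with $\res$, since it does so on $\mathsf R$. Passing to the closed point of $\mathsf O$ and summing over the blocks, we obtain $D_c(\Bun_G')\simeq D_{-1/rc}(\Bun'_{\ck G})$.
\end{proof}

\end{document}
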